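# The forbidden intersection problem for permutations has threshold n/4

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ellis and Lifshitz asked for which $t$ the largest family of permutations of $[n]$, no two of which agree in exactly $t-1$ points, has size $(n-t)!$. This was known for $t\le cn/\log n$. We show that the threshold is $t=(1/4+o(1))n$. We also find a second threshold: the maximum is $(1+o(1))(n-t)!$ until $t/n$ reaches $(5-\sqrt5)/10$, and just beyond that point it is asymptotically at least twice as large.

## 1. Introduction

Call $F\subseteq S_n$ *$k$-avoiding* if no two of its members agree in exactly $k$ points. Let $M(n,k)$ be the largest size of such a family. It is the independence number of the Cayley graph of $S_n$ generated by the permutations with exactly $k$ fixed points. For $k=0$ this is the derangement graph, and the Deza–Frankl theorem $M(n,0)=(n-1)!$ [DF] motivated the study of its spectrum by Ku and Wales [KW].

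Throughout, $t=k+1$ and $N=n-t$. A *$t$-star* is the set of all permutations with prescribed values at $t$ given points. It is $k$-avoiding and has size $N!$. The Erdős–Sós problem for permutations asks whether it is optimal.

**Previous results.** For large $n$, the equality $M(n,k)=(n-t)!$ was proved

- for $t=2$ by Ellis [E];
- for $t=O(\log n/\log\log n)$ by Ellis and Lifshitz [EL];
- for $t=\tilde O(n^{1/3})$ by Kupavskii and Zakharov [KZ];
- for $t\le cn/\log n$ by Keller, Lifshitz and Sheinfeld [KLS].

The last result is the best known. It is deduced from a statement about two families that is false for $t\gg n/\log n$. For $t$ linear in $n$, the known general bound is $M(n,k)\le (n!)^{1-\delta}$, due to Keevash and Long [KL]; see the account in [KeLS, §2.1]. Ellis and Lifshitz asked for the true range of the equality (see [KLS, Question 4]).

One can instead forbid all agreements below $t$. After [EFP, KZ, KLMS, K], that problem has been solved for large $n$ in [KKLS], and stars are optimal up to $t\approx n/2$. To my knowledge, the earlier counterexamples for the problem considered here also begin at $t=(1/2-o(1))n$.

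**New results.** We answer the question of Ellis and Lifshitz up to $o(n)$.

**Theorem 1.**

(a) For every $\varepsilon>0$ and $n\ge n_0(\varepsilon)$, if $0\le k\le(1/4-\varepsilon)n$ then $M(n,k)=(n-t)!$. The only extremal families are the $t$-stars.

(b) If $n$ is large and $n/4+n/\log n\le k\le n-1$, then $M(n,k)>(n-t)!$.

**Theorem 2.** Let $\alpha_*=(5-\sqrt5)/10=0.27639\ldots$ and $\varepsilon>0$.

(a) There is $c=c(\varepsilon)>0$ such that the following holds for large $n$ and $0\le k\le(\alpha_*-\varepsilon)n$. If $F$ is $k$-avoiding and $|F|\ge\frac12(n-t)!$, then all but at most $e^{-cn}(n-t)!$ members of $F$ lie in one $t$-star. In particular, $M(n,k)\le(1+e^{-cn})(n-t)!$.

(b) If $(\alpha_*+\varepsilon)n\le k\le n/2-1$, then $M(n,k)\ge(2-o(1))(n-t)!$.

**Method.** The spectral proof for $k=0$ does not extend. For $k\ge1$, the normalised eigenvalue indexed by $(n-1,1)$ is $(k-1)/(n-1)\ge0$, so stars cannot attain Hoffman's bound.

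We work at three levels of precision. Section 3 finds the structure of a large family up to factors $n^{o(n)}$. Sections 4 and 5 reduce the error to $e^{o(n)}$, by coupling all stars simultaneously, and deduce Theorem 2(a). Section 6 shows that any permutations outside the main star exclude a larger number inside it.

Several ideas are borrowed. Combining the Frankl–Wilson method with sums of primes is due to Keevash and Long [KL]. Studying the family of pairwise intersections goes back to Frankl and Füredi [FF]. Spread approximation and peeling come from [KZ, K], and global restrictions are used as in [KLMS].

## 2. Notation, tools and constructions

We view a permutation as a set of $n$ *edges* in $[n]\times[n]$, one in each row and each column. A *matching* is a subset of a permutation, and a *$t$-matching* has $t$ edges. For a matching $K$, let $\langle K\rangle$ be the set of permutations containing it. The *tails* of $K$ are the sets $\sigma\setminus K$ with $\sigma\in\langle K\rangle$. They form a copy of $S_{n-|K|}$.

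We write $\mu$ for density in the evident ambient set, $(a)_j=a!/(a-j)!$, and $\dim X=\log_n|X|$. Other logarithms are natural. Distance means Hamming distance.

Upper bounds are proved along sequences of instances with $n\to\infty$, and we pass to subsequences freely. The letters $\varepsilon,\delta,\gamma,\theta,\eta$ denote positive constants. An estimate valid for every sequence holds uniformly, as one sees by choosing the worst instance for each $n$. Note that $e^{O(n)}=n^{o(n)}$ and $N!=n^{N-o(n)}$.

We use five standard results.

**(T1) Primes.** Fix $b\in\{3,4\}$ and positive reals $a_1,\dots,a_b$ with sum $1$. Every large integer $d\equiv b\pmod 2$ is a sum of primes $p_i=(a_i+o(1))d$. For $b=3$ this is Vinogradov's theorem with prescribed ranges, a special case of [GT]. For $b=4$, first subtract a prime.

**(T2) Spread lemma** [ALWZ]. A nonempty set family is *$r$-spread* if each set $X$ lies in at most an $r^{-|X|}$ fraction of its members. Let $n$ be large, and let a $\sqrt n$-spread family have members of size at most $n$. Then a uniformly random subset of the ground set contains a member with probability greater than $1/2$.

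**(T3) Concentration** [Ma, Mc]. There is an absolute $c_0>0$ such that subsets $A,B$ of $Q^m$, or of $S_m$, at distance at least $d$ satisfy $\mu(A)\mu(B)\le e^{-c_0d^2/m}$.

**(T4) Shearer's inequality** [CGFS]. If $x$ is a random vector indexed by $V$, the average of $H(x_I)$ over the $m$-subsets $I$ of $V$ is at least $(m/|V|)H(x)$. In particular, a subset of $Q^V$ of density $\mu$ has a projection to some $m$ coordinates of density at least $\mu^{m/|V|}$.

**(T5) Petridis's lemma** [P]. Let $A',B$ be nonempty subsets of a finite group, and suppose no nonempty subset of $A'$ has a smaller ratio than $\kappa=|A'B|/|A'|$. Then $|CA'B|\le\kappa|CA'|$ for every $C$.

**Lemma 2.1.** Let $A$ be a nonempty set of tails and $A^+$ its $\theta n$-neighbourhood. For large $n$, $\mu(A^+)\ge\mu(A)^{1-1/r}$, where $r=\lceil3/\theta\rceil$.

*Proof.* Identify the tails with $S_m$, where $m\le n$. Let $B$ consist of the permutations moving at most $\theta n$ points. It is invariant under conjugation, and $B^r=S_m$. Choose a nonempty $A'\subseteq A$ minimising $\kappa=|A'B|/|A'|$. Since $A'B=BA'$, iterating (T5) gives $m!\le\kappa^r|A|$. Also $|A^+|=|AB|\ge\kappa|A|$. ∎

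**Proof of Theorem 1(b).** Let $S$ be the identity matching on $[t]$.

Suppose first that $n\le3k+1$. The cyclic shift by $\max(1,\min(t,n-t))$ agrees with each member of $\langle S\rangle$ in at most $\max(n-2t,0)<k$ points. So it can be added to $\langle S\rangle$.

Now let $n\ge3k+2$. Let $T$ be the identity matching on $\{t+1,\dots,2t\}$, and put $U=[k]$ and $U'=\{2t+1,\dots,2t+k\}$. Define
$$B=\{\tau\in\langle T\rangle:\tau(U)=U',\ \tau(U')=U\}.$$
Then $B$ is disjoint from $\langle S\rangle$, and $|B|=k!^2(N-2k)!\ge3^{-N}N!$.

If $\sigma\in\langle S\rangle$ and $\tau\in B$, they disagree throughout $U\cup U'$. So $|\sigma\cap\tau|\le|\sigma\cap T|+N-2k$. This is less than $k$ unless $|\sigma\cap T|\ge j:=4k+1-n$. The fraction of such $\sigma$ is at most $\binom tj/(N)_j\le1/j!$, which is less than $3^{-n}$ because $j\ge4n/\log n$. Deleting these $\sigma$ and adding $B$ gives a larger $k$-avoiding family. ∎

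**Proof of Theorem 2(b).** Take $S,T$ as above and $W=\{2t+1,\dots,n\}$. By the inequalities of Markov and Chebyshev, almost every member of $\langle S\rangle$ has at most $\sqrt n$ edges of $T$ and at most $(n-2t)^2/N+n^{2/3}$ edges in $W\times W$. Keep these, and keep the analogous members of $\langle T\rangle$.

Two kept permutations from different stars agree in at most $(n-2t)^2/N+o(n)$ points. This is less than $k$, because $(1-2x)^2/(1-x)<x$ for $\alpha_*<x\le1/2$. ∎

## 3. Codes

A *code* is a subset of $Q^M$ for finite sets $Q$ and $M$; its length is $|M|$. It is *$k$-avoiding* if no two words, equal or not, agree in exactly $k$ coordinates. Thus a $k$-avoiding code of length $k$ is empty.

**Lemma 3.1 (descent).** Let $A,B\subseteq Q^M$, and suppose no $x\in A$ and $y\in B$ agree in exactly $k$ coordinates. Let $J\subseteq M$ and $D\subseteq Q^{M\setminus J}$. Suppose each $z\in D$ is the common restriction of some $x_z\in A$ and $y_z\in B$ that differ at every coordinate of $J$. Then $D$ contains a $k$-avoiding code of size at least $4^{-|J|}|D|$.

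*Proof.* Colour $J\times Q$ red and blue at random. Keep $z$ if $x_z$ is red throughout $J$ and $y_z$ is blue throughout $J$. This has probability $4^{-|J|}$. If $z,z'$ are kept, they agree in as many coordinates as $x_z,y_{z'}$ do. ∎

**Lemma 3.2** ([FW, F]). Let $p$ be prime. If no two distinct words of $C\subseteq[q]^m$ have distance divisible by $p$, then $|C|\le2^mq^{p-1}$.

*Proof.* For $x\in C$, the function $y\mapsto1-d(x,y)^{p-1}\in\mathbb F_p$ restricts on $C$ to the indicator of $x$. These functions are therefore independent. They lie in the span of the indicators of assignments to at most $p-1$ coordinates. ∎

The next lemma is a form of the Keevash–Long theorem with an explicit exponent.

**Lemma 3.3.** There are absolute constants $C_0,d_0$ such that, if $d=m-k\ge d_0$, every $k$-avoiding code in $[q]^m$ has size at most $C_0^m\,q^{m-\min(k+1,\,d/5)}$.

*Proof.* Put $g=\min(k+1,d/5)$. By (T1), $d=p_1+\dots+p_b$ with $b\le4$ and primes $p_i\ge d/5$. Let $f(\ell)$ be the largest size of a $k$-avoiding code of length $\ell$.

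Take such a code with $\ell=k+p_1+\dots+p_i$, and put $p=p_i$. Consider the words with no other word at distance $p$. Apply Lemma 3.2 to them, first fixing $\ell-2p+1$ coordinates if $\ell\ge2p$. Their number is at most
$$2^mq^{\max(p-1,\ell-p)}\le2^mq^{\ell-g}.$$
Classify each remaining word by the $p$-set on which it differs from a chosen partner. By Lemma 3.1, each class has at most $q^p4^mf(\ell-p)$ words. Hence
$$f(\ell)\le2^mq^{\ell-g}+8^mq^pf(\ell-p).$$
Iterate at most four times, starting from $f(k)=0$. ∎

For the rest of this section the alphabet is $[n]$ and lengths are at most $n$. A *$J$-fibre* of a code is a class of words that agree outside $J$.

**Lemma 3.4.** Let $C\subseteq[n]^M$, $U\subseteq M$ and $s\ge0$, with $\dim C\ge|M\setminus U|+s+1$. Then for some $J\subseteq U$, at least $|C|/(2n^{s+2})$ of the $J$-fibres have more than $n^s$ words.

*Proof.* At least half the words lie in $U$-fibres of size greater than $n^s$. Take a maximal chain $\emptyset=J_0\subset J_1\subset\dots\subset U$. For each such word, consider the first $i$ at which its $J_i$-fibre has more than $n^s$ words. Some $i\ge1$ occurs for at least $|C|/2n$ words. A $J_i$-fibre contains at most $n^{s+1}$ of these words. ∎

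**Proposition 3.5.** Every $k$-avoiding code $C$ of length $m$ has $\dim C\le\max(2k,m-k)+o(n)$.

*Proof.* Let $\varphi(m)$ be the largest dimension at length $m$. Suppose that
$$\varphi(m_0)\ge\max(2k,m_0-k)+\gamma n$$
for some $0<\gamma<1$. Put $\lambda=1/2+\gamma/4$, and choose $0\le m\le m_0$ maximising $\varphi(m)-\lambda m$.

Averaging the two lower bounds on $\varphi(m_0)$ gives
$$(1-\lambda)m\ge\varphi(m)-\lambda m\ge\varphi(m_0)-\lambda m_0\ge(1-\lambda)k+3\gamma n/4.$$
So $d:=m-k\ge\gamma n$. Also $\varphi(m)\ge\varphi(m_0)-(m_0-m)\ge d+\gamma n$.

By (T1), write $d=p_1+\dots+p_b$, where $b\le4$, the $p_i=\Omega(n)$ are primes, and the partial sums $P_i$ satisfy $P_{i-1}\le\gamma p_i/4$. We show by induction on $i$ that
$$\varphi(m-P_i)\ge\varphi(m)-P_i-o(n).\tag{1}$$

This is trivial for $i=0$. For the inductive step put $P=P_{i-1}$ and $p=p_i$, and take a largest code of length $m-P$. Its dimension $h$ is at least $p+\gamma n-o(n)$. Apply Lemma 3.4 with $U=M$ and $s=p+n/\log n$. We get $n^{h-p-o(n)}$ fibres of size greater than $e^nn^p$.

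By Lemma 3.2, each of these fibres contains two distinct words whose distance is divisible by $p$. For at least a $2^{-n}$ fraction of the fibres, the two words differ on the same set, of size $\ell p$ say. Lemma 3.1 and the choice of $m$ give
$$\varphi(m)-P-p-o(n)\le\varphi(m-P-\ell p)\le\varphi(m)-\lambda(P+\ell p).$$
If $\ell\ge2$, this implies $\gamma p/2\le P/2+o(n)$, which is false. So $\ell=1$, and (1) follows.

For $i=b$, (1) gives a nonempty $k$-avoiding code of length $k$, a contradiction. ∎

**Corollary 3.6.** Let $C\subseteq[n]^M$ be $k$-avoiding, of length $m$ and dimension $h$. Let $U\subseteq M$ and $s\ge0$ satisfy
$$h-s\ge\max(2k,|M\setminus U|)+\Omega(n).$$
Then there is $J\subseteq U$ with
$$|J|\le s+(m-k-h)+o(n)$$
such that at least $n^{h-s-o(n)}$ of the $J$-fibres have at least $n^{s-o(n)}$ words.

*Proof.* In each large fibre from Lemma 3.4, choose a word $x$, and classify the words of the fibre by the set on which they differ from $x$. Some class has at least $2^{-n}n^s$ words. For at least a $2^{-n}$ fraction of the fibres, this class corresponds to the same set $J$. This gives the required $J$-fibres.

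Lemma 3.1 gives a $k$-avoiding code of length $m-|J|$ and dimension at least $h-s-o(n)$. This exceeds $2k$ by $\Omega(n)$, so Proposition 3.5 yields $h-s\le m-|J|-k+o(n)$. ∎

**Proposition 3.7.** Let $k\le0.3n$, and let $F\subseteq S_n$ be $k$-avoiding with $\dim F\ge N-o(n)$. Then $\dim F=N+o(n)$, and some $t$-star contains $n^{N-o(n)}$ members of $F$.

*Proof.* The first claim follows from Proposition 3.5. Fix $\gamma\le0.01$. We maintain $C\subseteq F$ and a set $V$ of rows such that
$$\dim C\ge N-o(n),\qquad\dim\big(C|_{[n]\setminus V}\big)\le N-|V|+o(n).\tag{2}$$
Start with $C=F$ and $V=\emptyset$.

While $|V|\le N-2\gamma n$, apply Corollary 3.6 with $U=[n]\setminus V$ and $s=\gamma n$. It gives $J\subseteq U$ with $|J|=\gamma n+o(n)$. Replace $C$ by the union of its large $J$-fibres, which still has dimension $N-o(n)$. Each restriction of the new $C$ outside $V\cup J$ extends to $n^{|J|-o(n)}$ restrictions outside $V$. So (2) holds with $V\cup J$ in place of $V$.

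After boundedly many steps, $N-2\gamma n<|V|\le N+o(n)$. The most popular restriction outside $V$ is a matching with at least $t-o(n)$ edges, and it lies in at least $n^{N-2\gamma n-o(n)}$ members. Make it a $t$-matching by deleting edges, or by adding $o(n)$ most popular edges. Since $\gamma$ was arbitrary, the result follows. ∎

## 4. Decomposition into pieces

In this section $F\subseteq S_n$ is $k$-avoiding and $k\le0.3n$.

A *piece* is a pair $(K,A)$, where $K$ is a matching and $A$ is a nonempty set of its tails with $K\cup a\in F$ for all $a\in A$. We call these permutations its *members* and $K$ its *kernel*. Its *weight* is
$$\omega(K)=(n-|K|)!/N!,$$
so it has $\omega(K)\mu(A)N!$ members.

**Lemma 4.1.** Let $s=o(n)$ be an integer with $s\to\infty$. Call $K$ an *$s$-kernel* if $t+5s\le|K|\le t+25s$ and some piece $(K,A)$ has $A$ $\sqrt n$-spread.

(a) For any $t$-matching $S$, the $s$-kernels with $|K\cap S|\ge t-s$ have total weight at most $e^{o(n)}$.

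(b) Let $t-s\le|P|\le t$ and $G\subseteq F\cap\langle P\rangle$. All but at most $n^{-2s}N!$ members of $G$ can be partitioned into pieces whose kernels are distinct $s$-kernels containing $P$.

*Proof.* (a) Let $K,K'$ be $s$-kernels on the same rows. By (T2) and a random two-colouring of $[n]^2$, their spread pieces contain disjoint tails. The corresponding members intersect exactly in $K\cap K'$. Hence $|K\cap K'|\ne k$.

Fix $P\subseteq K\cap S$ of size $\max(t-s,0)$, and fix the rows of $K\setminus P$. There are $e^{o(n)}$ choices. The possible sets $K\setminus P$ form a $(k-|P|)$-avoiding code of length at most $26s$. Since $|K|-k\ge5s\ge5(k-|P|+1)$, Lemma 3.3 bounds their number by $C_0^{26s}n^{|K|-t}$. Each has weight at most $(n/2)^{-(|K|-t)}$. The product is $e^{O(s)}$.

(b) Fix $t+5s-|P|$ further rows, and split $G$ by the values on them. This gives at most $n^{6s}$ classes, each inside some $\langle P'\rangle$ with $|P'|=t+5s$.

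While a class has at least $n^{-8s}(n-|P'|)!$ members left, choose $K\supseteq P'$ maximising $n^{|K|/2}$ times the number of remaining members containing $K$. Remove those members as a piece. By maximality its tails are $\sqrt n$-spread. With $y=|K|-|P'|$, maximality also gives
$$n^{8s+y/2}\ge(n-|P'|)_y\ge(n/2e)^y\ge n^{0.9y}.$$
So $y\le20s$. At most $n^{-2s}N!$ members remain in total. ∎

**Lemma 4.2.** Let $S$ be a $t$-matching and $w\ge d_0$. At most $e^{O(n)}n^{N-w/5}$ permutations $\sigma\in F\cap\langle S\rangle$ have a partner $\tau\in F$ with
$$|\sigma\cap\tau|\ge k+w\quad\text{and}\quad|\tau\cap S|\le k-w.$$

*Proof.* Fix the set $M$ of rows where $\sigma$ and its partner agree. There are at most $2^n$ choices. Let $m=|M|$, and let $u\le k-w$ be the number of rows of $S$ in $M$.

By Lemma 3.1, at least a $4^{-n}$ fraction of the restrictions $\sigma|_M$ form a $k$-avoiding code. Deleting its $u$ constant coordinates leaves a $(k-u)$-avoiding code. By Lemma 3.3 there are at most $e^{O(n)}n^{m-u-w/5}$ restrictions. Each extends to at most $n^{N-(m-u)}$ members of $\langle S\rangle$. ∎

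**Proposition 4.3.** Suppose $\dim F\ge N-o(n)$. There are $w=o(n)$ and disjoint pieces, with kernels of size $t+o(n)$, that cover all but $e^{-n}|F|$ members and have the following property.

Call two pieces *linked* if a member of one and a member of the other agree in at least $k+w$ points. Then the pieces linked to any given piece have total weight at most $e^{o(n)}$. Moreover, their kernels each contain $t-o(n)$ edges of one $t$-matching. All error terms are uniform over the pieces.

*Proof.* Repeatedly remove the members of the most popular $t$-star, until at most $e^{-2n}|F|$ members remain. By Proposition 3.7, the list $\mathcal S$ of $t$-matchings used has size $n^{o(n)}$. Label each removed $\sigma$ by its matching $S(\sigma)$.

Choose an integer $w=o(n)$, tending to infinity, such that $n^{w/5}$ exceeds $|\mathcal S|^2n^N/|F|$ by a superexponential factor. This is possible because that quantity is $n^{o(n)}$. Discard $\sigma$ in either of the following cases.

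1. Some $\tau\in F$ has $|\sigma\cap\tau|\ge k+w$ and $|\tau\cap S(\sigma)|\le k-w$.
2. Some $S'\in\mathcal S$ has $|\sigma\cap S'|>k-w$ and $|S(\sigma)\cap S'|\le k-2w$.

Lemma 4.2 bounds the first kind. A permutation of the second kind contains $S(\sigma)$ and $w$ further edges of $S'$, so there are at most $|\mathcal S|^22^nn^{N-w}$ of them. Altogether at most $e^{-2n}|F|$ permutations are discarded. For the survivors,
$$|\sigma\cap\tau|\ge k+w\ \Longrightarrow\ |\tau\cap S(\sigma)|>k-w\ \Longrightarrow\ |S(\sigma)\cap S(\tau)|\ge t-2w.$$

Apply Lemma 4.1(b) with $s=2w$ to the survivors of each label. This loses at most $e^{-2n}|F|$ more members. If a piece has label $S$, every piece linked to it has a kernel $K$ with $|K\cap S|\ge t-s$. A given $K$ occurs for at most $\binom{|K|}t=e^{o(n)}$ labels. Lemma 4.1(a) completes the proof. ∎

We will use two observations.

**(O1)** Let $L$ be constant. If among any $L$ pieces of a collection two are linked, the collection has total weight at most $e^{o(n)}$. Indeed, every piece in it is linked to a piece of a maximal pairwise unlinked subcollection.

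**(O2)** If $L\ge2$ subsets of an $n$-set each have size at least $xn$, their average pairwise intersection is at least $(x^2-1/L)n$. This follows from Cauchy–Schwarz.

## 5. Proof of Theorem 2(a)

Assume $k/n\to\alpha\le\alpha_*-\varepsilon$.

### 5.1. The dense pieces are all linked

**Lemma 5.1.** There are $r$ and $\eta_0>0$, depending only on $\varepsilon$, such that the pieces of Proposition 4.3 satisfy the following for each $\eta\le\eta_0$.

(a) The pieces with $\mu(A)<e^{-\eta n}$ have at most $e^{-\eta n/r+o(n)}N!$ members in total.

(b) Any two pieces with $\mu(A)\ge e^{-\eta n}$ are linked.

*Proof.* Put $u_1=1-\alpha$ and $u_{i+1}=u_i-u_i^2$. On $[0,\alpha_*]$, the function $u_1^4+u_2^4+u_3^4-\alpha$ has derivative at most $-1+8/125$. At $\alpha_*$ we have $u_2=1/5$, $u_3=4/25$ and $u_1^4=0.44-0.6\alpha_*$. So its value there is
$$0.44225536-1.6\alpha_*>0.$$
Also $(1-2\alpha)^2/(1-\alpha)>\alpha$ for $\alpha<\alpha_*$. Thus there is $\theta=\theta(\varepsilon)>0$ with
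$$u_1^4+u_2^4+u_3^4\ge\alpha+10\theta,\qquad\frac{(1-2\alpha)^2}{1-\alpha}\ge\alpha+10\theta.\tag{3}$$
Let $r=\lceil3/\theta\rceil$.

(a) Take independent uniform permutations $\pi_1,\pi_2,\pi_3$, common to all pieces. For a piece $(K,A)$, build a random tail $T_K$ in three rounds. In round $i$, add every edge of $\pi_i$ whose row and column are still unused by $K$ and by earlier rounds. Then complete the tail uniformly at random.

By hypergeometric concentration, with probability $1-o(1)$ round $i$ adds $(u_i^2+o(1))n$ edges for each $i$. Call this event *typical*. Permuting the rows outside $K$ preserves the distribution and the typical event, and acts transitively on the tails. So $T_K$ is uniform even conditionally on that event.

Call the piece *active* if its outcome is typical and $T_K$ is within distance $\theta n$ of $A$. By Lemma 2.1 this has probability at least $\frac12\mu(A)^{1-1/r}$.

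Take any $L=\lceil1/\theta\rceil$ active pieces. Apply (O2) inside each $\pi_i$ and add the three estimates. Two of the random tails share at least $(\sum u_i^4-3\theta-o(1))n$ edges. By (3), their pieces have members agreeing in at least $(\alpha+5\theta-o(1))n$ points, so they are linked.

By (O1), the active pieces always have total weight at most $e^{o(n)}$. Taking expectations,
$$\sum_{(K,A)}\omega(K)\mu(A)^{1-1/r}\le e^{o(n)}.$$
This implies (a).

(b) Let $K,K'$ be the kernels. Consider the rectangle formed by the rows and columns used by neither. With probability $1-o(1)$, a uniform tail of either kernel has at least $\big((1-2\alpha)^2/(1-\alpha)-o(1)\big)n$ edges in it. Given their number, these edges form a uniform matching of that size in the rectangle. So we can couple two uniform tails so that one of these two matchings contains the other.

If $\eta<c_0\theta^2$, then by (T3) each tail lies within distance $\theta n$ of the tails of its piece with probability $1-o(1)$. By (3) the pieces are linked. ∎

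### 5.2. Producing an exact number of agreements

Call $(K,A)$ *global* if a uniform $a\in A$ satisfies
$$\Pr(X\subseteq a)\le1.01^{|X|}/(n-|K|)_{|X|}$$
for all $X$ of size at most $n-|K|$.

**Lemma 5.2.** Let $\eta$ be a sufficiently small constant and $0\le j=o(n)$. Let $(K,A)$ and $(K',B)$ be global pieces with
$$\mu(A),\mu(B)\ge e^{-\eta n},\qquad|K|,|K'|\le n/2,\qquad|K\triangle K'|\le300\eta n.$$
For large $n$, a member of the first and a member of the second agree in exactly $|K\cap K'|+j$ points.

*Proof.* Implied constants in this proof are absolute. Delete the tails in $A$ that meet $K'$, and those in $B$ that meet $K$. This removes an $O(\eta)$ fraction, so the globalness bound still holds up to a factor $1+O(\eta)$. It remains to find $a\in A$ and $b\in B$ with $|a\cap b|=j$.

Put $n_1=n-|K|$. Choose an alphabet $Q$ of even size $q=n_1+O(\eta n)$ containing the free columns of both kernels, adding a dummy symbol if necessary. Fix a set $V$ of $v=\lfloor\sqrt\eta\,n\rfloor$ rows used by neither kernel.

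*Step 1: a random colouring.* Independently in each row, colour a uniformly random half of $Q$ red and the other half blue. Let $Y$ count the entirely red tails in $A$, so $\mathbb EY=2^{-n_1}|A|$. Put $z=2(q-1)/(q-2)$. For independent uniform $a,a'\in A$,
$$\frac{\mathbb EY^2}{(\mathbb EY)^2}=\Big(1-\frac1{q-1}\Big)^{n_1}\mathbb E\,z^{|a\cap a'|}.$$
Expand $z^{|a\cap a'|}=\sum_{X\subseteq a\cap a'}(z-1)^{|X|}$. Globalness bounds the last expectation by $(1+O(\eta))e^{1.01(z-1)}$. So the ratio is at most $e^{0.01+O(\eta)}\le1.02$. By Chebyshev's inequality, $Y\ge\frac12\mathbb EY$ with probability at least $0.92$.

Let $Y'$ count the ordered pairs of red tails of $K$ that agree on $V$. A uniform permutation $\pi$ satisfies $\mathbb E\,2^{\mathrm{fix}(\pi)}\le e$, so
$$\mathbb EY'\le e\,n_1!\,(n_1-v)!\,2^{v-2n_1}.$$
With probability at least $0.99$, $Y'$ is at most $100$ times this bound. When both events hold, Cauchy–Schwarz shows that the number of restrictions to $V$ of red tails in $A$ is at least
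$$Y^2/Y'\ge\frac{\mu(A)^2(n_1)_v}{400e\,2^v}\ge(q/2)^ve^{-O(\eta n)}.$$
The same argument applies to the blue tails in $B$. So at least half of all colourings satisfy the final bound for both $A$ and $B$. Call these colourings good.

*Step 2: uncolouring a few rows.* Let $W$ be a uniform good colouring. Given $W$, choose $x$ uniformly among the restrictions to $V$ of red tails in $A$. Choose $y$ likewise from the blue tails in $B$.

Let $m=L(j+1)$, where $L$ is a large absolute constant. Then $m\le v$. By (T4), some $m$-set $I\subseteq V$ satisfies
$$H(x_I\mid W)+H(y_I\mid W)\ge2m\log(q/2)-O(\sqrt\eta\,m).\tag{4}$$

Let $W_I$ and $W'$ be the colourings on and off $I$, and put $D=\binom q{q/2}$. At least half of all colourings are good, so $H(W_I\mid W')\ge m\log D-\log2$. Since $x_I$ is red, $H(W_I\mid x_I,W')\le m\log(D/2)$. Expanding $H(x_I,W_I\mid W')$ in both orders gives
$$H(x_I\mid W')\ge H(x_I\mid W)+(m-1)\log2.$$
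The same holds for $y_I$. By (4), for some value of $W'$ the conditional supports $A',B'\subseteq Q^I$ of $x_I,y_I$ satisfy
$$\mu(A')\mu(B')\ge\tfrac14e^{-O(\sqrt\eta\,m)}.\tag{5}$$

Words of $A'$ extend to tails in $A$ that are red off $I$. Words of $B'$ extend to tails in $B$ that are blue off $I$. So it suffices to find a word of $A'$ and a word of $B'$ that agree in exactly $j$ coordinates.

*Step 3: descent.* Suppose there are none. For small $\eta$ and large $L$, (5) and (T3) show that at least half of $A'$ lies within distance $m/2$ of $B'$. Choose a nearby word of $B'$ for each of these words, and keep the most popular set of disagreements.

Lemma 3.1 gives a $j$-avoiding code of length between $m/2$ and $m$ and density at least $e^{-O(m)}$. For $L\ge2d_0+12$, Lemma 3.3 bounds that density by
$$C_0^mq^{-(j+1)}=(C_0q^{-1/L})^m.$$
This is a contradiction, since $q\to\infty$. ∎

### 5.3. Peeling

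The next lemma is the peeling argument of [KZ, K]. We include a proof. A family is *$t$-intersecting* if any two members, equal or not, share at least $t$ edges.

**Lemma 5.3.** Let $n$ be large, $t\le0.28n$ and $b=\lfloor n/200\rfloor$. Let $\mathcal K$ be a $t$-intersecting family of matchings of size at most $t+b$. Either some $t$-matching lies in all its members, or $\big|\bigcup_{K\in\mathcal K}\langle K\rangle\big|<0.49N!$.

*Proof.* To *reduce* a family, repeatedly replace a member by a proper subset while keeping the family $t$-intersecting. In a reduced family, every proper subset of a member meets some member in fewer than $t$ edges.

Let $\mathcal K_b$ be a reduction of $\mathcal K$. Let $\mathcal W_i$ consist of the members of $\mathcal K_i$ of size $t+i$, and let $\mathcal K_{i-1}$ be a reduction of $\mathcal K_i\setminus\mathcal W_i$. Stop when the family is empty or is a single $t$-matching. If this holds for $\mathcal K_b$, we are done.

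Consider a stage $i$ before stopping. A set $X$ of size $t+i-l$ lies in at most $(i+1)^l$ members of $\mathcal W_i$. Indeed, if $l>0$ and $X$ lies in such a member, then some $A\in\mathcal K_i$ has $|A\cap X|=t-d$ with $d\ge1$. Every member containing $X$ contains $d$ of the at most $i+d$ edges of $A\setminus X$. Since $\binom{i+d}d\le(i+1)^d$, the claim follows by induction on $l$.

Because $\mathcal K_i$ is reduced, it has members $A,B$ with $|A\cap B|=t$. A member missing $j$ edges of $A\cap B$ contains $j$ edges of each of $A\setminus B$ and $B\setminus A$. Therefore
$$|\mathcal W_i|\le\sum_{j=0}^i\binom tj\binom ij^2(i+1)^{i-j}.$$
Put $x=t/(N-b)\le0.392$, and note that $(b+1)/(N-b)\le0.008$. The stars of the members of all the $\mathcal W_i$ have total size at most $N!$ times
$$\sum_{1\le j+l\le b}\frac{x^j}{j!}\binom{j+l}j^2\Big(\frac{j+l+1}{N-b}\Big)^l.$$
The terms with $l=0$ sum to at most $e^x-1<0.48$. The others sum to $O(1/n)$, using $\binom{j+l}j^2\le4^{j+l}$.

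Finally, suppose the process ends with $\mathcal K_{i-1}=\{T\}$. All members of $\mathcal K_i\setminus\mathcal W_i$ properly contain $T$. As above, for some $d\ge1$ each of them contains one of at most $(i+1)^d$ sets of size $t+d$. Their stars contribute at most $0.008N!$. ∎

### 5.4. Completion of the proof

Let $|F|\ge N!/2$, and fix a sufficiently small $\eta=\eta(\varepsilon)$. Apply Proposition 4.3 and discard the pieces of density below $e^{-\eta n}$. By Lemma 5.1 and Proposition 4.3, the remaining pieces

- cover all but $e^{-n}|F|+e^{-\eta n/r+o(n)}N!$ members;
- have total weight at most $e^{o(n)}$;
- have kernels that pairwise share at least $t-o(n)$ edges.

In particular, $|F|\le e^{o(n)}N!$.

Refine each remaining piece $(K,A)$ as follows. While its remaining members have density at least $e^{-\eta n}$ in $\langle K\rangle$, choose $K^*\supseteq K$ maximising $1.01^{-|K^*|}$ times their density in $\langle K^*\rangle$. Remove those containing $K^*$ as a new piece. By maximality this piece is global and has density at least $e^{-\eta n}$, and $|K^*\setminus K|\le101\eta n$. The refinement leaves out at most $e^{-\eta n+o(n)}N!$ further members.

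If two new kernels shared at most $k$ edges, they would share $k-j$ edges with $0\le j=o(n)$. Lemma 5.2 would then give two members of $F$ with exactly $k$ agreements. So the new kernels form a $t$-intersecting family.

Their stars cover at least $(1/2-o(1))N!$ permutations. By Lemma 5.3 they all contain one $t$-matching $S$. Thus $|F\setminus\langle S\rangle|\le e^{-\eta n/r+o(n)}N!$, which proves Theorem 2(a) with $c=\eta/2r$. ∎

## 6. Proof of Theorem 1(a)

Let $S$ be the identity matching on $[t]$, and let $R=([n]\setminus[t])^2$. Assume $k/n\to\alpha$.

### 6.1. A coupling adapted to the main star

Define a random permutation $Z$ as follows. Choose $z\in\{0,\dots,t\}$ uniformly, and then choose a uniform permutation with exactly $z$ edges in $[t]^2$.

**Lemma 6.1.** Suppose $0<\alpha\le1/4$. Let $|K|=t+o(n)$, and let $A$ be a set of tails of $K$. With probability at least $\mu(A)/n^2$, some $a\in A$ satisfies
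$$|a\cap Z|\ge(1-2\alpha-o(1))n,\qquad|a\cap Z\cap R|\ge((1-2\alpha)^2-o(1))n.$$

*Proof.* Divide the rows and the columns into class 1, namely $[t]$, and class 2, the rest. This divides $[n]^2$ into four blocks, and $R$ is block $(2,2)$. We normalise edge counts by $n$ and suppress $o(1)$ terms.

Let $\rho_i$ and $\chi_i$ be the fractions of the class-$i$ rows and columns not used by $K$. Then
$$(1-\alpha)\rho_2=1-\alpha-\alpha\rho_1\ge1-2\alpha,\tag{6}$$
and likewise for $\chi$. The *type* of a tail is its matrix of block counts. It has the form
$$\begin{pmatrix}x&\alpha\rho_1-x\\ \alpha\chi_1-x&1-\alpha-\alpha\rho_1-\alpha\chi_1+x\end{pmatrix},\qquad x=\xi\alpha\min(\rho_1,\chi_1),\quad0\le\xi\le1.\tag{7}$$

Fix the most popular type in $A$. Put $\zeta=\max(\alpha,\xi)$, and condition on $z=\lfloor\zeta t\rfloor$. Let $\Gamma$ consist of the edges of $Z$ that avoid the rows and columns of $K$. By hypergeometric concentration, with probability $1-o(1)$ its block counts are
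$$\begin{pmatrix}\alpha\zeta\rho_1\chi_1&\alpha(1-\zeta)\rho_1\chi_2\\ \alpha(1-\zeta)\rho_2\chi_1&(1-2\alpha+\alpha\zeta)\rho_2\chi_2\end{pmatrix}.\tag{8}$$
Condition on this too. If $\xi<\alpha$, delete block $(1,1)$ from $\Gamma$.

*The matching $\Gamma$ is large.* By (6), its count in $R$ is at least $(1-\alpha)^2\rho_2\chi_2\ge(1-2\alpha)^2$. If $\xi\ge\alpha$, its total count is at least $1-2\alpha$, because $K$ excludes at most $2|K|$ edges of $Z$. If $\xi<\alpha$, the entries of (8) sum to $(1-\alpha)^2$ and we deleted at most $\alpha^2$. This again leaves at least $1-2\alpha$.

*Its block counts are at most those in (7).* For block $(1,1)$ this is immediate. For block $(1,2)$,
$$\alpha(1-\zeta)\rho_1\chi_2\le\alpha\rho_1(1-\xi)\le\alpha\rho_1-x,$$
and block $(2,1)$ is symmetric. For block $(2,2)$, (6) gives
$$\begin{aligned}(1-\alpha)^2\rho_2\chi_2&=\big(1-\alpha(1+\rho_1)\big)\big(1-\alpha(1+\chi_1)\big)\\&\le1-2\alpha-\alpha\rho_1-\alpha\chi_1+4\alpha^2\\&\le1-\alpha-\alpha\rho_1-\alpha\chi_1,\end{aligned}\tag{9}$$
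where we used $\alpha\le1/4$. This settles the case $\xi<\alpha$.

When $\zeta=\xi$, the required inequality for block $(2,2)$ is affine in $\xi$. It holds at $\xi=0$ by (9). It holds at $\xi=1$ because
$$(1-\alpha)\rho_2\chi_2\le(1-\alpha)\min(\rho_2,\chi_2)=1-\alpha-\alpha\max(\rho_1,\chi_1).$$

So, after deleting $o(n)$ uniformly chosen edges from its blocks, we can extend $\Gamma$ to a tail of the fixed type. Choose the extension uniformly. The construction is invariant under the row and column permutations that preserve the classes and fix the rows and columns of $K$. These act transitively on the tails of a given type, so the resulting tail is uniform in its type. It lies in $A$ with probability at least $\mu(A)/(t+1)$. The events we conditioned on have probability $(1-o(1))/(t+1)$. ∎

### 6.2. No permutation lies outside the star

Let $k\le(1/4-\varepsilon)n$, and let $F$ be $k$-avoiding with $|F|\ge N!$. Relabel rows and columns so that the star from Theorem 2(a) is $\langle S\rangle$. Put
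$$B=F\setminus\langle S\rangle,\qquad\beta=|B|/N!,\qquad\nu=|\langle S\rangle\setminus F|/N!.$$
Then
$$\nu\le\beta\le e^{-cn}.\tag{10}$$
It suffices to show that $B$ is empty, so suppose it is not. Choose $1\le i\le t$ such that
$$B_i=\{\tau\in B:|\tau\cap S|=t-i\}$$
has at least $\beta N!/n$ members, and put $\kappa=i-1$.

Let $\tau\in B_i$, and let $X\subseteq\tau\cap R$ have $\kappa$ edges. Then $|\tau\cap(S\cup X)|=k$. At least a third of the permutations of two or more points are derangements. So at least a third of the members of $\langle S\cup X\rangle$ have no further edge of $\tau$, and these are missing from $F$. Consequently, if members of $B_i$ supply $Y$ distinct such sets $X$ on one fixed set of $\kappa$ rows, then
$$\nu\ge\tfrac13Yn^{-\kappa}.\tag{11}$$

After passing to a subsequence, one of three cases holds.

**Case 1: $\beta\le n^{-\delta n}$ for some constant $\delta>0$.**

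At the cost of a factor $4^n$, restrict $B_i$ so that all members have the same intersection $P$ with $S$, and their edges in $R$ occupy the same set $U$ of rows. Deleting the rows of $P$ gives a $\kappa$-avoiding code $C$ of length $m=N+i$. At most $2i$ of its coordinates lie outside $U$, so $|U|\ge\kappa$.

Put $h=\dim C$ and $\Delta=m-\kappa-h$. Then $\beta=n^{-\Delta+o(n)}$, so $\Delta=\Omega(n)$. Let $y$ be the largest dimension of a projection of $C$ to $\kappa$ coordinates of $U$. By (11), the following inequality contradicts (10):
$$y\ge\kappa-\Delta+\Omega(n).\tag{12}$$

Since $m-4\kappa\ge n-4k\ge4\varepsilon n$, we have
$$\kappa-\Delta\le h-2\kappa-4\varepsilon n.\tag{13}$$
If $h\le2\kappa+\varepsilon n$, then (12) follows from $y\ge0$.

Otherwise apply Corollary 3.6 with $s=h-2\kappa-\varepsilon n$. We get $J\subseteq U$ with $|J|\le s+\Delta+o(n)$ and $\dim(C|_J)\ge s-o(n)$. If $|J|\le\kappa+\varepsilon n$, then $y\ge s-\varepsilon n-o(n)$, and (13) gives (12). If $|J|>\kappa+\varepsilon n$, then (T4) gives
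$$\kappa-y\le\frac\kappa{|J|}(\Delta+o(n))\le(1-\varepsilon)\Delta+o(n),$$
which again gives (12).

**Case 2: $\beta=n^{-o(n)}$ and $i=o(n)$.**

There are $e^{o(n)}$ possible intersections $P=\tau\cap S$ for $\tau\in B_i$. Keep the most popular one. Choose $s=o(n)$ with $s\ge i$ and $n^{-s}\le e^{-n}\beta$. The two parts of Lemma 4.1 give a piece $(K,A)$ inside $B_i$ with $|K|=t+o(n)$ and $\mu(A)\ge\beta e^{-o(n)}$.

Each tail has at least $n-|K|-2t\ge n/5$ edges in $R$. Keep the tails for which these edges occupy the most popular row set $U$. Their projection to $[n]^U$ has density at least $\beta e^{-O(n)}$, which is $\beta^{O(1)}$ by (10). By (T4), some projection to $\kappa$ of these rows has density at least $\beta^{O(\kappa/n)}=\beta^{o(1)}$. Now (11) gives $\nu\ge\beta^{o(1)}/3>\beta$, contradicting (10).

**Case 3: $\beta=n^{-o(n)}$ and $i\ge\delta n$ for some constant $\delta>0$.**

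Here $0<\alpha<1/4$. Choose $0<\theta\le\delta/2$ with $(1-2\alpha)^2\ge\alpha+10\theta$, and let $r=\lceil3/\theta\rceil$.

Let $E$ be the set of $\sigma\in\langle S\rangle$ that agree with some member of $B_i$ in at least $k+\theta n$ points. By Lemma 4.2, $|E\cap F|\le n^{N-\Omega(n)}\le\beta N!$. Together with (10), this gives $|E|\le2\beta N!$.

Apply Proposition 4.3 to the $k$-avoiding family $B_i$. Its pieces satisfy
$$\sum_{(K,A)}\omega(K)\mu(A)\ge\beta/2n.\tag{14}$$
Sample $Z$, and call $(K,A)$ *active* if some $a\in A$ has
$$|a\cap Z|\ge(1-2\alpha-2\theta)n,\qquad|a\cap Z\cap R|\ge((1-2\alpha)^2-2\theta)n.$$
Apply Lemma 6.1 to the $\theta n$-neighbourhood of $A$ and use Lemma 2.1. This gives
$$\Pr\big((K,A)\text{ is active}\big)\ge\mu(A)^{1-1/r}/n^2.\tag{15}$$

Extend $S\cup(Z\cap R)$ uniformly at random to a permutation $\sigma$. By symmetry, $\sigma$ is uniform in $\langle S\rangle$. If any piece is active, then $\sigma\in E$. So the probability that some piece is active is at most $2\beta$. In particular, (15) gives $\mu(A)\le2n^2\beta$ for every piece.

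By (O2), among any $\lceil1/\theta\rceil$ active pieces, two have members sharing at least
$$\big((1-2\alpha-2\theta)^2-\theta\big)n\ge(\alpha+5\theta)n$$
edges. These two are linked. By (O1), the active pieces always have total weight at most $e^{o(n)}$. Taking expectations and using (15),
$$\sum\omega(K)\mu(A)^{1-1/r}\le e^{o(n)}\beta.$$
Since every $\mu(A)\le2n^2\beta$, it follows that
$$\sum\omega(K)\mu(A)\le e^{o(n)}\beta^{1+1/r}\le e^{-cn/r+o(n)}\beta.$$
This contradicts (14).

All three cases are impossible. So $B$ is empty and $F=\langle S\rangle$. ∎

**What remains open.** We have not computed $n_0(\varepsilon)$, located the first threshold more precisely than $n/4+o(n)$, or found the exact value of $M(n,k)$ beyond it.
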